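# How many Poncelet porisms make an ellipse?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that near any non-circular ellipse, finitely many Poncelet porisms force a billiard table to be an ellipse, and that their periods may be taken arbitrarily large. In the other direction, every smooth strictly convex table can be perturbed, on an arbitrarily short arc, into a non-elliptic table with infinitely many porisms. This answers Tabachnikov's question whether a table other than an ellipse can have two. We also show that Weill's theorem accounts for all invariant vertex sums of the elliptic billiard.

## 1. Introduction

A *table* is a closed convex curve whose support function $h(\psi)$ is $C^2$ and satisfies $R=h+h''>0$. Its point with outer normal $\mathrm e^{i\psi}$ is $\gamma(\psi)=(h+ih')\mathrm e^{i\psi}$. We write $|\cdot|_r$ for the $C^r$ norm.

Let $q\ge3$. The table has a *$q$-porism* if it carries a homeomorphism $f$ of order $q$ and rotation number $1/q$ such that $P,f(P),f^2(P),\dots$ is a billiard trajectory for every $P$. This is the weakest form of an "integrable rational caustic of rotation number $1/q$". By Poncelet's theorem an ellipse has a $q$-porism for every $q$. We call the corresponding trajectories its *$q$-gons*.

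Many quantities are constant along these families. Tran [T] derives several of them from a theorem of Weill [W]. After polar duality at a focus, Weill's theorem says that the unit vectors from the focus to the vertices have a constant sum. Two questions lie behind this subject. Are there other such laws? And how much of Poncelet's phenomenon is special to conics? The second is a form of the Birkhoff conjecture.

### Known results

*Rigidity.*

- Kaloshin and Sorrentino [KS], extending [ADK], proved that a table near an ellipse with rational caustics of all rotation numbers $1/q$, $q\ge3$, is an ellipse.
- Koval [Ko] needs only rotation numbers below a given $1/q_0$. He uses some numerators larger than one and excludes a locally finite set of eccentricities.
- Huang [H] treats every non-circular ellipse, using an infinite set of rational rotation numbers in any prescribed interval.
- Non-perturbative results, such as [BM] and the preprints [O], assume a continuous family of caustics.

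All these results require infinitely many caustics. Huang notes explicitly that his theorem does not give rigidity from finitely many.

*Flexibility.* Tables with one rational caustic are plentiful [BZ], and they are dense [KZ]. Tabachnikov asked whether any table other than an ellipse has rational caustics with two different rotation numbers [BMMT, Question 4.7]. I know of no earlier example. Kaloshin and Koudjinan [KK] rule out certain deformations of the circle, and record as open whether several rational caustics can be created simultaneously by a perturbation.

### New results

Let $L_q(h;\psi)$ be the largest perimeter of an inscribed convex $q$-gon with a vertex at $\gamma(\psi)$.

**Theorem A.** *Let $E$ be a non-circular ellipse and let $q_0\ge3$. There are integers $q_1,r$ and constants $\eta,C>0$ with the following property. If $|h-h_E|_{2r}<\eta$ and the table $h$ has a $q$-porism for each $q$ with $q_0\le q\le q_1$, then it is an ellipse. More generally, whenever $|h-h_E|_{2r}<\eta$, there is an ellipse $E_1$ with*
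$$|h-h_{E_1}|_r\le C\max_{q_0\le q\le q_1}\big(\operatorname{osc}L_q(h;\cdot)\big)^{1/2}.$$

**Theorem B.** *Take any $C^\infty$ table, any open arc of it, and any infinite set $Q$ of positive integers. An arbitrarily $C^\infty$-small change of the table inside that arc produces a $C^\infty$ table which is not an ellipse and has a $q$-porism for infinitely many $q\in Q$. Each of these porisms has a smooth strictly convex caustic.*

Let $\mathcal W$ be the five-dimensional space of functions on $E$ spanned by $1$ and the coordinates of the unit vectors from the two foci.

**Theorem C.** *Let $E,q_0,q_1,r$ be as in Theorem A, and let $g$ be a real function on $E$.*

*(a) If $g$ is continuous, then its sum over the vertices of the $q$-gons is constant for every $q\ge q_0$ if and only if $g\in\mathcal W$.*

*(b) If $g\in C^r$, the periods $q_0\le q\le q_1$ suffice.*

**Corollary D.** *For every non-circular ellipse $E$, any table that is sufficiently $C^{2r}$-close to $E$ and has the same unmarked length spectrum is congruent to $E$.*

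Koval [Ko] proved local length-spectral uniqueness outside an exceptional set of eccentricities. Huang [H] obtained the conclusion of Theorem C(a) assuming constant sums for all rational rotation numbers in an interval. The two tools of §3, continuation by a Volterra equation and local involutions, also appear in [H]. The use of complex singularities in this problem goes back to [PR, KS].

The main new ingredient is common to Theorems A and B. Different porisms preserve different measures on the table. When the linearized equations are differentiated $r$ times, the densities of these measures appear to the power $r$, so for large $r$ only the largest term matters. In §4 this gives a left inverse of the linearization. In §6 it gives a right inverse.

The numbers $q_1$ and $r$ come from compactness and are not explicit, so Theorem A may require more derivatives than [KS, Ko, H]. It does not cover the circle. The tables in Theorem B are not claimed to be analytic.

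## 2. Preliminaries

The first two lemmas are classical.

**Lemma 1.** *If a table has a $q$-porism, then $L_q$ is constant and the polygons of the porism are the only maximizers.*

*Proof.* Use arc length $s$ and lift $f$ to $\mathbb R$. The chord length $D(s,t)$ satisfies $\partial_1\partial_2D>0$. By the reflection law we may define $U$ by
$$U'(s)=\partial_2D(f^{-1}s,s)=-\partial_1D(s,fs).$$
Put $N(s,t)=D(s,t)+U(s)-U(t)$. Then $\partial_2N$ has the sign of $f(s)-t$, so $N(s,\cdot)$ is maximal exactly at $f(s)$. Both partial derivatives of $N$ vanish there. Hence $m(s)=N(s,fs)$ satisfies $m(s')\ge N(s',fs)\ge m(s)-C(s'-s)^2$ for $s'$ near $s$, and so $m$ is constant. Now sum $N$ over the sides of a polygon. ∎

**Lemma 2.** *Fix $q$. Let $h_1$ be the support function of an ellipse near $E$. Let $\psi=\psi_0,\dots,\psi_{q-1}$ be the vertices of one of its $q$-gons, and $\delta_j$ the angles between the sides and the ellipse. Then, uniformly for small $|n|_2$,*
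$$L_q(h_1+n;\psi)=L_q(h_1)+2\sum_j n(\psi_j)\sin\delta_j+O(|n|_2^2).$$

*Proof.* Fix $\psi_0$ and regard the perimeter as a function of the other normal angles $\Psi$. For $h_1$ it has a unique maximum $\Psi_*$. This maximum is nondegenerate, because $\partial_2^2N=-\partial_1\partial_2D/f'<0$ on the graph of $f$.

Passing to $h_1+n$ changes the perimeter function by $O(|n|_1)$ everywhere, and its gradient near $\Psi_*$ by $O(|n|_2)$. So the new maximum is the new value at $\Psi_*$, up to $O(|n|_2^2)$. The $j$-th vertex moves by $(n+in')\mathrm e^{i\psi_j}$, and the gradient of the perimeter with respect to this vertex is $2\sin\delta_j\,\mathrm e^{i\psi_j}$. ∎

We recall the standard description of the elliptic billiard [CF, PR]. Write the ellipse as $(a\sin\varphi,b\cos\varphi)$, with eccentricity $e\in(0,1)$, and put
$$Y=(1-e^2\sin^2\varphi)^{-1}.$$
For the caustic with squared semi-axes $a^2-\lambda^2$ and $b^2-\lambda^2$, put $\varepsilon=\lambda^2/a^2$ and $k^2=e^2/(1-\varepsilon)$. In the variable $u=F(\varphi,k)$ the billiard map is
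$$u\mapsto u+\Delta,\qquad \operatorname{sn}(\Delta/2,k)=\lambda/b,$$
and $\sin\delta=\sqrt{\varepsilon Y}$.

The rotation number $\omega=\Delta/(4K(k))$ is an odd analytic function of $\lambda$ with positive derivative. So $\varepsilon=\alpha\omega^2+O(\omega^4)$, with $\alpha>0$, is even and analytic in $\omega$ near $0$.

We use the coordinates $x=F(\varphi,e)/K(e)$ and $\theta_\omega=F(\varphi,k)/K(k)$, both in $\mathbb R/4\mathbb Z$. They are related by
$$\theta_\omega'(x)=c(\varepsilon)\,(1-\varepsilon Y(x))^{-1/2},\qquad \theta_\omega(0)=0,\qquad c(0)=1,\tag{1}$$
with $c$ analytic. A subscript $q$ refers to $\omega=1/q$. The $q$-gon through $x$ has vertices $x_j=\theta_q^{-1}(\theta_q(x)+4j/q)$.

Put $\Sigma_qg(x)=\sum_jg(x_j)$, and let $\Sigma_q^0g$ be $\Sigma_qg$ minus its mean. Lemma 2 reads
$$L_q(h_1+n)=L_q(h_1)+2\sqrt{\varepsilon_q}\;\Sigma_q(n\sqrt Y)+O(|n|_2^2).\tag{2}$$

The support functions of ellipses form a five-dimensional manifold. Let $T_E$ be its tangent space at $E$. By Lemma 1 and (2),
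$$\Sigma_q^0(n\sqrt Y)=0\qquad\text{for all }n\in T_E\text{ and all }q.\tag{3}$$
Finally, the focal distances are $a(1\pm e\sin\varphi)$. Hence $\mathcal W$ is $Y$ times the space of trigonometric polynomials in $\varphi$ of degree at most two.

## 3. Proof of Theorem C(a)

Let $g$ be continuous, with $\Sigma_q^0g=0$ for all $q\ge q_0$. We shall show that $g\in\mathcal W$. By (3) and a dimension count this gives
$$\mathcal W=\sqrt Y\,T_E,\tag{4}$$
and hence also the converse.

### Step 1. A Volterra equation

The function $Y(x)=\operatorname{dn}^{-2}(K(e)x,e)$ is elliptic. Put $\tau_0=K'(e)/K(e)$. The poles of $Y$ are double and form the set
$$\Lambda=\{m+im'\tau_0:\ m,m'\text{ odd}\}.$$
Since $Y$ is even about each pole, its powers have no residues. So the Taylor coefficients of $\theta_\omega(x)$ in $\omega$ are meromorphic on $\mathbb C$, with poles in $\Lambda$. The same holds for the coefficients $a_m$ in
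$$A(x,\omega):=\theta_\omega'(x)\exp\Big(-\frac{i\pi}{2\omega}\big(\theta_\omega(x)-x\big)\Big)=1+\sum_{m\ge1}a_m(x)\Big(\frac{2\omega}{i\pi}\Big)^m .$$

Put $d(x)=\min(1,\operatorname{dist}(x,\Lambda))$. On each bounded set,
$$|a_m(x)|\le (C/d(x))^m.\tag{5}$$
Indeed, join $0$ to $x$ by a path of bounded length on which $|Y|\le Cd(x)^{-2}$ and $\int|Y|\le C/d(x)$. For complex $|\omega|\le c\,d(x)$, formula (1) gives $|\theta_\omega'(x)|\le C$ and $|\theta_\omega(x)-x|\le C|\omega|$. So $|A|\le C$, and Cauchy's estimate gives (5).

Since $\Sigma_qg$ is constant, the Fourier coefficients of $g$ of order $\pm q$ in the variable $\theta_q$ vanish. Thus
$$\int_0^4g(x)A(x,1/N)\,\mathrm e^{-i\pi Nx/2}\,dx=0\qquad(|N|\ge q_0).$$
Let $f_m=a_mg$, so that $|f_m|_0\le C^m$ on $\mathbb R$. Fix $N_0\ge q_0$ much larger than $C$. Split periodic functions as $f=f^\flat+f^\sharp$, according to the frequencies $|N|<N_0$ and $|N|\ge N_0$. With $D^{-1}$ denoting the primitive of mean zero, we get
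$$g^\sharp+\sum_{m\ge1} D^{-m}f_m^\sharp=0 .$$

Let $I$ denote integration from $0$. Then
$$V:=g+\sum_m I^mf_m=g^\flat+\sum_m I^mf_m^\flat-\sum_m\sum_{j<m}(D^{j-m}f_m^\sharp)(0)\frac{x^j}{j!}.$$
The right side is entire. The first series converges on $\mathbb C$ because of the factor $1/m!$ produced by $I^m$. In the second, the Cauchy–Schwarz inequality gives $|D^{-l}f^\sharp|_0\le C'N_0^{1-l}|f|_0$ for $l\ge1$, so the $m$-th term is $O\big((C/N_0)^m\mathrm e^{N_0|x|}\big)$.

Therefore $g$ satisfies
$$g(x)+\int_0^xB(x,y)g(y)\,dy=V(x),\qquad B(x,y)=\sum_{m\ge1}a_m(y)\frac{(x-y)^{m-1}}{(m-1)!}.$$
The kernel is holomorphic on $\mathbb C\times(\mathbb C\setminus\Lambda)$. By Picard iteration, $g$ extends holomorphically to the plane cut along the vertical rays that run from the points of $\Lambda$ away from $\mathbb R$.

On a radial segment approaching a pole, with $y$ preceding $x$, we have $|x-y|\le d(y)$. There (5) gives $|B(x,y)|\le C/d(y)$. Gronwall's inequality yields
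$$|g(x)|\le C\,d(x)^{-C}\qquad(|\operatorname{Im}x|\le\tau_0).\tag{6}$$

### Step 2. The complex ellipse

Put $z=\mathrm e^{i\varphi}=z_k(u)=\operatorname{cn}u+i\operatorname{sn}u$. Here $K$ and $K'$ refer to the modulus $k$. We have
$$z_k(t+iK')=\frac{ik\operatorname{sn}t}{1+\operatorname{dn}t}.$$
By the argument principle, $z_k$ maps the strip $0<\operatorname{Im}u<K'$, modulo $4K$, biholomorphically onto the unit disc minus the slit
$$\sigma_k=i[-r_k,r_k],\qquad r_k=\frac{k}{1+\sqrt{1-k^2}} .$$
The upper edge of the strip covers the slit twice, and its only critical points are $t=\pm K$.

Take first $k=e$. Step 1 says that $g(z)$ is holomorphic in the closed unit disc minus $\sigma_e$. It continues analytically across the open slit from each side. At the tips $\pm ir_e$, where $\sin\varphi=\pm1/e$, it grows at most polynomially.

Now let $q\ge q_0$ be odd and take $k=k_q>e$, so that $\sigma_k\supset\sigma_e$ and $\Delta=4K/q$. The function $G=g\circ z_k$ is holomorphic in the strip, and $\sum_jG(u+j\Delta)$ is constant there. Moreover $G$ continues across the upper edge, except possibly at the preimages of $\pm ir_e$.

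From $\operatorname{sn}(\Delta/2)=\lambda/b$ one gets $k\operatorname{sn}(K+\Delta/2)=e$. So these preimages are the four points $iK'\pm K\pm\Delta/2$. Since $q$ is odd, the orbit of $iK'+K+\Delta/2$ under translation by $\Delta$ contains exactly two of them, namely $iK'+K\pm\Delta/2$.

Use the local parameter $\zeta(\tau)=z_k(iK'+K+\Delta/2+\tau)$ at the tip $ir_e$. The slit corresponds to $\tau\ge0$, and $z_k(iK'+K-\Delta/2+\tau)=\zeta(-\tau)$. We conclude that
$$g(\zeta(\tau))+g(\zeta(-\tau))=H(\tau)\qquad(\operatorname{Im}\tau<0),\tag{7}$$
with $H$ holomorphic near $0$.

### Step 3. Two involutions

Let $\iota_q$ be the local involution $\zeta(\tau)\mapsto\zeta(-\tau)$. In the coordinate $w=\sin\varphi-1/e$, which does not depend on $q$,
$$\iota_q(w)=-w+b_qw^2+\cdots,\qquad b_q=\frac{\operatorname{sn}''}{(\operatorname{sn}')^2}\bigg|_{\operatorname{sn}=1/e}=\frac e{1-e^2}+\frac e{\varepsilon_q}.$$
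Take two different odd periods $p,q\ge q_0$. Then $T=\iota_q\circ\iota_p=w+\beta w^2+\cdots$ with $\beta\ne0$. If the first nonconstant term of a meromorphic germ $F$ is $cw^n$, then
$$F\circ T-F=cn\beta\, w^{n+1}+\cdots.\tag{8}$$

By (7), the jump of $g$ across the slit near the tip is $\pm(H(\tau)-H(-\tau))$. So it extends to a holomorphic germ that is odd under both $\iota_p$ and $\iota_q$. This germ is $T$-invariant, hence constant by (8), hence zero.

By analyticity the jump vanishes along the whole slit. By (6), $g$ is meromorphic at the tip. Now (7) shows that $g\circ T-g$ is holomorphic, so by (8) the pole of $g$ is at most simple.

The other tip is treated in the same way. Since $g$ is real on the unit circle, reflection shows that it is a rational function of $z$, with at most simple poles at the four zeros of $1-e^2\sin^2\varphi$ and no others. Thus $g\in\mathcal W$. ∎

## 4. Finitely many periods control the high frequencies

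In this section $p$ and $q$ are odd and at least $q_0$. Put $\ell_q=\log\theta_q'$.

**Lemma 3.** *There is no upper semicontinuous function $\Phi:\mathbb R/4\mathbb Z\to[-\infty,0]$, $\Phi\not\equiv-\infty$, with the following property: for every $q$ and every $x$, the $q$-gon through $x$ has another vertex $x'$ such that*
$$\Phi(x')-\ell_q(x')\ge\Phi(x)-\ell_q(x).$$

*Proof.* Suppose that $\Phi$ exists.

**Folding.** The symmetries $x\mapsto\pm x$ and $x\mapsto\pm x+2$ preserve the families of $q$-gons and the functions $\ell_q$. Replacing $\Phi$ by the maximum of its four images, we may assume that it is symmetric. We fold the circle onto the quadrant $[0,1]$.

Call $x\in[0,1]$ a *$q$-mirror* if $q\theta_q(x)\in\{1,\dots,q-1\}$. If two distinct vertices of a $q$-gon fold to $x$ and $x'$, then
$$q\theta_q(x')\equiv\pm q\theta_q(x)\pmod 2.\tag{9}$$
If $x\ne x'$, it follows that a $q$-mirror lies between them. If $x=x'$, the two vertices are not opposite, because $q$ is odd. So they are exchanged by a reflection and do not lie on an axis, and then $x$ is itself a $q$-mirror.

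**Location of the maxima.** Let $W_q$ be the maximum of $F_q=\Phi-\ell_q$, and let $M_q\subset[0,1]$ be the set where it is attained. By the hypothesis and the previous paragraph, the convex hull of $M_q$ contains a $q$-mirror $y_q$.

The function $Y$ is strictly increasing on $[0,1]$. So (1) shows that
$$\ell_p-\ell_q\text{ is strictly increasing on }[0,1]\text{ when }p<q.\tag{10}$$
Let $p<q$, $x\in M_p$ and $x'\in M_q$. Adding $F_p(x)\ge F_p(x')$ and $F_q(x')\ge F_q(x)$, and using (10), gives $x\le x'$. In particular $y_q$ is nondecreasing and tends to a limit $x_*\in(0,1]$.

The integers $n_q=q\theta_q(y_q)=qy_q+O(1/q)$ satisfy
$$n_{q+2}-n_q=2x_*+q(y_{q+2}-y_q)+o(1).$$
Since $\sum1/q$ diverges, $\liminf q(y_{q+2}-y_q)=0$. Hence $2x_*$ is an integer, and $x_*\in\{\frac12,1\}$.

The numbers $qx_*-n_q$ are at least $-o(1)$, and their successive differences are integers that are at most $o(1)$. So they are eventually equal to a constant $s\ge0$. In fact $s\ge\frac12$: if $x_*=\frac12$ this is because $q$ is odd, and if $x_*=1$ because $n_q<q$. As $M_q\subset[y_{q-2},y_{q+2}]$, we obtain
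$$x=x_*-\frac{s+o(1)}q\qquad\text{for }x\in M_q.\tag{11}$$

**Size of the maxima.** Add constants to the $\ell_q$ so that $\ell_q(x_*)=0$. As $x\uparrow x_*$ we have $Y(x_*)-Y(x)\sim\beta(x_*-x)^\kappa$ for some $\beta>0$. Here $\kappa=1$ if $x_*=\frac12$, and $\kappa=2$ if $x_*=1$. Differentiating $\ell$ with respect to $\varepsilon$ gives
$$\ell_p(x)-\ell_q(x)=\big(\tfrac\beta2+o(1)\big)(\varepsilon_q-\varepsilon_p)(x_*-x)^\kappa\tag{12}$$
as $p,q\to\infty$ and $x\uparrow x_*$. For all $p$ and $q$,
$$F_q\le U_{p,q}:=W_p+\ell_p-\ell_q,\qquad\text{with equality on }M_p.\tag{13}$$

Thus $W_q-W_{q+2}$ lies between the values of $\ell_{q+2}-\ell_q$ at a point of $M_{q+2}$ and at a point of $M_q$. Put $c=\alpha\beta/2$. Since $\varepsilon_q-\varepsilon_{q+2}\sim4\alpha q^{-3}$, formulas (11) and (12) give $W_q-W_{q+2}\sim4cs^\kappa q^{-3-\kappa}$. So $W_q$ has a limit $W$, and
$$W_q-W\sim\frac{2cs^\kappa}{\kappa+2}\,q^{-2-\kappa}.$$

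Fix $\xi>0$. If $p/q\to s/\xi$ and $q(x_*-x)\to\xi$, it follows that
$$U_{p,q}(x)=W+cq^{-2-\kappa}\big(G(\xi)+o(1)\big),\qquad G(\xi)=\xi^\kappa-\frac{\kappa\,\xi^{\kappa+2}}{(\kappa+2)s^2}.\tag{14}$$
The function $G$ increases on $(0,s)$ and is not symmetric about its maximum $s$. Indeed $G(s-d)-G(s+d)$ equals $2d^3/(3s^2)$ for $\kappa=1$, and $4d^3/s$ for $\kappa=2$. With $d=1/8$ we get
$$G(s-d)>\max\{G(s+d),\,G(s-2d)\}.\tag{15}$$

**The contradiction.** Choose $p$ with $p/q\to s/(s-d)$, and choose $x\in M_p$. By (11), (13) and (14),
$$F_q(x)=W+cq^{-2-\kappa}\big(G(s-d)+o(1)\big),\qquad q\theta_q(x)=n_q+d+o(1).$$
So $x$ is not a $q$-mirror. By (9), every other vertex of the $q$-gon through $x$ folds to a point $x'$ with
$$q(x_*-x')\ge s+d-o(1)\qquad\text{or}\qquad q(x_*-x')\le s-2d .$$

In the first case apply (13) with a period $p'$ such that $p'/q\to s/(s+d)$. Then $U_{p',q}$ is increasing by (10). In the second case take $p'/q\to s/(s-2d)$, so that $U_{p',q}$ is decreasing. In either case $F_q(x')$ is at most the value of $U_{p',q}$ at the endpoint of the stated range. By (14) and (15), for large $q$ we have $F_q(x')<F_q(x)$ at all the other vertices. This contradicts the hypothesis. ∎

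**Proposition 4.** *There are $r\ge q_0$ and $C$ such that, for all ellipses near $E$ and all $g\in C^r$,*
$$|g|_r\le C\Big(\max_{q_0\le q\le r}|\Sigma_q^0g|_r+|g|_0\Big).$$

*Proof.* We claim that for some $r>q_0$, all eccentricities within $1/r$ of $e$, and all continuous $v$,
$$|v|_0\le\exp(r^2)\max_{q\le r}\ \max_x\Big|\sum_jv(x_j)\,\theta_q'(x_j)^{-r}\Big|.\tag{16}$$
Otherwise, for every large $r$ there are an eccentricity $e_r\to e$ and a function $v_r$ with $|v_r|_0=1$ for which all these sums are smaller than $\exp(-r^2)$. Put
$$\Phi(x)=\limsup_{r\to\infty,\ y\to x}\ \frac1r\log|v_r(y)|.$$
This function is upper semicontinuous and has maximum $0$.

Fix $q$ and a point $x$ with $\Phi(x)>-\infty$. Take a sequence $(r,y)$ realizing the upper limit. In the sum over the $q$-gon through $y$, the term at $y$ has modulus
$$\exp\big(r(\Phi(x)-\ell_q(x)+o(1))\big),$$
which is far larger than $\exp(-r^2)$. So another term is at least $1/(2q)$ times as large. Pass to a subsequence along which its index $j\ne0$ is fixed. In the limit,
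$$\Phi(x_j)-\ell_q(x_j)\ge\Phi(x)-\ell_q(x).$$
This inequality is trivial when $\Phi(x)=-\infty$. So $\Phi$ contradicts Lemma 3, and (16) is proved.

The $r$-th derivative of $\Sigma_qg$ with respect to $\theta_q$ equals $\sum_jg^{(r)}(x_j)\theta_q'(x_j)^{-r}+O(|g|_{r-1})$. Apply (16) to $v=g^{(r)}$, and remove $|g|_{r-1}$ by interpolation. ∎

## 5. Rigidity

Fix $r$ as in Proposition 4.

**Proposition 5.** *There are $q_1$ and $C$ such that, for every ellipse $E_1$ near $E$ and every $n\in C^r$ orthogonal to $T_{E_1}$ in $L^2(d\psi)$,*
$$|n|_r\le C\max_{q_0\le q\le q_1}|\Sigma_q^0(n\sqrt Y)|_r .$$
*Here $\Sigma_q$ and $Y$ refer to $E_1$.*

*Proof.* Otherwise there are ellipses $E_m\to E$ and functions $n_m\perp T_{E_m}$ with $|n_m|_r=1$ and $|\Sigma_q^0(n_m\sqrt Y)|_r<1/m$ for $q_0\le q\le m$. By Proposition 4, $|n_m|_0$ stays away from zero. So a subsequence converges uniformly to a nonzero $n\perp T_E$, and $\Sigma_q^0(n\sqrt Y)=0$ for all $q\ge q_0$. By Theorem C(a) and (4), $n\in T_E$. This is a contradiction. ∎

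Theorem C(b) follows by applying Proposition 5 to the component of $g/\sqrt Y$ orthogonal to $T_E$.

**Proof of Theorem A.** Choose the ellipse $E_1$ near $E$ whose support function is closest to $h$ in $L^2$. Then $n=h-h_{E_1}$ is orthogonal to $T_{E_1}$, and $|n|_{2r}\le C\eta$.

Put $\mathfrak d=\max_{q_0\le q\le q_1}\operatorname{osc}L_q(h;\cdot)$. For these finitely many $q$, formula (2) and the bound on $n$ give
$$|\Sigma_q^0(n\sqrt Y)|_0\le C(\mathfrak d+|n|_2^2),\qquad|\Sigma_q^0(n\sqrt Y)|_{2r}\le C\eta .$$
By the inequality $|v|_r\le C|v|_0^{1/2}|v|_{2r}^{1/2}$ and Proposition 5,
$$|n|_r\le C\eta^{1/2}\big(\mathfrak d^{1/2}+|n|_r\big).$$
For small $\eta$ this gives $|n|_r\le C\mathfrak d^{1/2}$. If the porisms exist, then $\mathfrak d=0$ by Lemma 1, and so $n=0$. ∎

**Proof of Corollary D.** Let $L$ be smaller than the perimeter of $E$. A closed trajectory in $E$ with a very short chord winds around a caustic very close to $E$, so it is longer than $L$. Hence the closed trajectories of length at most $L$ have boundedly many vertices and chords bounded below. They are critical points of finitely many analytic functions on compact sets, so they have only finitely many lengths. In particular each $L_q(h_E)$ is isolated in the length spectrum of $E$.

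Let $h$ be close to $h_E$ and let $q_0\le q\le q_1$. By the nondegeneracy shown in Lemma 2, the function $L_q(h;\cdot)$ is $C^1$ and its critical points give closed trajectories. Its maximum and minimum therefore belong to the length spectrum, and both are close to $L_q(h_E)$. So both equal $L_q(h_E)$. By Theorem A the table is an ellipse.

Finally, the length spectrum of an ellipse determines its perimeter, which is the least accumulation point. It also determines $b$, because the least element is $4b$: a closed trajectory in a convex body has length at least four times the inradius [G]. These two numbers determine the ellipse. ∎

## 6. Infinitely many porisms

The notation for the ellipse is no longer in force. We use the Lagrangian Newton method of Levi and Moser [LM], as Kaloshin and Zhang [KZ] do for one caustic. The difficulty is to create a new porism without destroying the earlier ones.

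### 6.1. Frames

A *frame* of period $q$ is an increasing smooth diffeomorphism $\varphi$ of $\mathbb R$ with $\varphi(t+2\pi)=\varphi(t)+2\pi$, together with the step $\nu=2\pi/q$. Write $v_\pm(t)=v(t\pm\nu)$, and put
$$\psi=\frac{\varphi_++\varphi}2,\qquad\delta=\frac{\varphi_+-\varphi}2,\qquad w=\frac{2\sin\delta}\nu,\qquad\sigma=\log(\psi^{-1})'.$$
We use the generating function of Bialy and Mironov [BM], which is linear in $h$:
$$S(\varphi,\varphi_+)=2h(\psi)\sin\delta,\qquad\partial_1\partial_2S=\tfrac12R(\psi)\sin\delta .$$
Direct differentiation gives
$$\mathcal E(h,\varphi):=\partial_2S(\varphi_-,\varphi)+\partial_1S(\varphi,\varphi_+)=\big(\gamma(\psi_-)-\gamma(\psi)\big)\cdot\mathrm e^{i\varphi},$$
where the dot is the Euclidean scalar product.

Suppose that $\mathcal E=0$ and $\delta<\pi/4$. Then the chord from $\gamma(\psi_-)$ to $\gamma(\psi)$ has outer normal angle $\varphi$. Since $\psi$ bisects $\varphi$ and $\varphi_+$, the reflection law holds, and the table has a $q$-porism. Its caustic has the support function $p$ given by
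$$p(\varphi)=h(\psi)\cos\delta-h'(\psi)\sin\delta .$$
We call the frame *exact* if in addition $p+p''>0$.

Put $f=R^{-2/3}$. Let $\varphi^\infty$ be the Lazutkin parametrization, that is, a diffeomorphism as above for which $R(\varphi^\infty)\,((\varphi^{\infty})')^3=c^3$ is constant. Approximate frames of all orders go back to Lazutkin [L]. We also need the first correction.

**Lemma 6.** *For a $C^\infty$ table there are frames $\varphi^q$ of period $q$, converging to $\varphi^\infty$ in $C^\infty$, such that $|\mathcal E(h,\varphi^q)|_0=O(q^{-N})$ for every $N$, and*
$$\sigma'=\tfrac13(\log R)'-\frac{c^2\nu^2}{120}\,(4f'''+f')+O(\nu^4).\tag{17}$$

*Proof.* We work with formal series in $\eta=\nu/2$. Shift the argument of $\psi$ and $\delta$ by $-\eta$, which does not change $\sigma$. Then $\psi=\cosh(\eta\partial)\varphi$ and $\delta=\tanh(\eta\partial)\psi$.

The expression $\mathcal E$ is the variational derivative of $\int2h(\psi)\sin\delta\,dt$. Since $\cosh(\eta\partial)$ is formally invertible, we may vary $\psi$ instead of $\varphi$. After expansion and integration by parts, the action is a constant minus
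$$\frac{\eta^3}3\int\Big[R\psi'^3+\eta^2\Big(2R\psi'\psi''^2-\frac{4R''+R}{20}\psi'^5\Big)+O(\eta^4)\Big]dt,$$
with $R$ and $R''$ evaluated at $\psi$. As $\psi'>0$, the Euler–Lagrange equation is equivalent to conservation of energy:
$$2R\psi'^3-\eta^2\Big(\frac{4R''+R}5\psi'^5+4\psi'^2\frac{d}{dt}(R\psi'')\Big)+O(\eta^4)=\text{const}.$$

Substitute $\psi=\varphi^\infty(t+\eta^2v_1+\eta^4v_2+\cdots)$, so that $R\psi'^3=c^3(1+\eta^2v_1'+\cdots)^3$. At order $\eta^{2j}$ the equation prescribes $v_j'$ up to a constant, and we choose the constant so that $v_j$ is periodic. Borel's lemma turns this formal solution into the frames $\varphi^q$.

For $\psi'=cR^{-1/3}$, the bracket multiplying $\eta^2$ in the energy equals $c^5(4f''+f)/5$. Since $\sigma(\psi)=\frac13\log R-\frac13\log(R\psi'^3)$, formula (17) follows. ∎

### 6.2. Good systems

By a preliminary small change inside the given arc, we arrange that the table is not an ellipse and that $4f'''+f'\neq0$ somewhere on the arc. Reflecting the picture if necessary, we find a closed interval $J$ of normal angles, interior to the arc, on which
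$$4f'''+f'<0.\tag{18}$$
Fix a smooth cutoff $\chi$, supported in the arc and equal to $1$ on $J$. Fix points $y_0<y_1<y_2<\cdots$ in $J$, and nonzero smooth functions $\chi_j\ge0$ supported in $(y_{j-1},y_j)$.

Consider frames $\varphi_1,\dots,\varphi_m$ of periods $q_1,\dots,q_m$. Let $\langle v\rangle_i$ be the average of $v$ over its $q_i$ translates by multiples of $\nu_i$. Let $\Pi_iv$ be $\langle v\rangle_i$ minus its mean. Thus $\Pi_i$ projects onto the space $X_i$ of $\nu_i$-periodic functions of mean zero. For a function $n$ on the circle and for $u\in X_i$, define
$$P_in=\Pi_i(w_i\cdot n\circ\psi_i),\qquad B_iu=\chi_i\cdot\Big(\frac u{\langle w_i\cdot\chi_i\circ\psi_i\rangle_i}\Big)\circ\psi_i^{-1}.$$
Then $P_iB_i=\mathrm{id}$. So the matrix $T=(P_iB_j)$, acting on $\prod X_i$, has the form $T=\mathrm{id}+K$, where $K$ has zero diagonal.

Call $(h,\varphi_1,\dots,\varphi_m)$ a *good system* if:

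1. $h$ is a smooth table satisfying (18), and each $\varphi_i$ is exact for it;
2. $\sigma_1'>\sigma_2'>\dots>\sigma_m'>\frac13(\log R)'$ on $J$;
3. the denominators in the $B_i$ are positive, and $T$ is injective on $C^r$ functions for some $r$.

Our table is a good system with $m=0$.

**Proposition 7.** *Take a good system with $m$ frames. For every sufficiently large $q$ there is a good system with $m+1$ frames, with the same first $m$ periods and with $q_{m+1}=q$. Its support function differs from $h$ only on $\operatorname{supp}\chi$. As $q\to\infty$, this function and the first $m$ frames tend in $C^\infty$ to the given ones.*

*Proof.* Add the frame $\varphi^q$ of Lemma 6, and consider smooth periodic perturbations
$$(h,\varphi_1,\dots,\varphi_m,\varphi^q)+z .$$
Indices now run up to $m+1$. All constants may depend on the given system. They do not depend on $q$ or $z$, provided that $q$ is large and $z$ is small in a fixed $C^r$ norm.

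Since $2\delta/\nu=\int_0^1\varphi'(t+s\nu)\,ds$, the weights $w_i$ are bounded below and satisfy $|w_i|_r\le C_r(1+|z|_{r+1})$. The denominators in the $B_i$ are also bounded below. For $i=m+1$ this holds because the denominator is a Riemann sum of a positive integral.

**Step 1. A uniform inverse for $T$.** At $z=0$ we have $\sigma_{m+1}\to\frac13\log R+\text{const}$ as $q\to\infty$. In this limit, choose constants $\kappa_i$ such that $\sigma_i+\kappa_i=\sigma_{i+1}+\kappa_{i+1}$ at $y_i$, for $1\le i\le m$. By condition 2, the function $\sigma_j+\kappa_j$ is strictly the smallest of these functions on $(y_{j-1},y_j)$. So there is $\mu>0$ such that, for large $q$ and small $z$,
$$\sigma_j+\kappa_j\le\sigma_i+\kappa_i-\mu\quad\text{on }\operatorname{supp}\chi_j\qquad(i\ne j).\tag{19}$$

For $i\ne j$ we have
$$K_{ij}u=\Pi_i(a_{ij}\cdot u\circ F_{ij}),\qquad F_{ij}=\psi_j^{-1}\circ\psi_i .$$
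Here $a_{ij}$ is supported in $\psi_i^{-1}(\operatorname{supp}\chi_j)$, and $|a_{ij}|_r+|F_{ij}'|_r\le C_r(1+|z|_{r+1})$. By (19), on the support of $a_{ij}$,
$$F_{ij}'=\exp(\sigma_j-\sigma_i)\circ\psi_i\le\exp(\kappa_i-\kappa_j-\mu).$$

Put $[u]_r=\max_i\exp(-r\kappa_i)\,|u_i^{(r)}|_0$. The projections $\Pi_i$ commute with differentiation and have norm at most $2$. Differentiating $r$ times gives an inequality of Lasota–Yorke type,
$$[Ku]_r\le C\exp(-r\mu)\,[u]_r+C_r\big(|u|_{r-1}+|z|_{r+1}|u|_0\big),$$
where $C$ does not depend on $r$. Indeed, the term containing $u^{(r)}$ gives the first summand. The terms containing $u^{(l)}$ with $l<r$ are bounded by $C_r|u|_l(1+|z|_{r-l+1})$, and interpolation bounds these by the second summand.

Fix $r_0$ so large that $C\exp(-r_0\mu)\le\frac12$ and condition 3 holds with $r=r_0-1$. Interpolating again, we get, for $r\ge r_0$ and $0\le s\le1$,
$$|u|_r\le C_r\big(|(\mathrm{id}+sK)u|_r+(1+|z|_{r+1})|u|_0\big).\tag{20}$$
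The embedding $C^r\subset C^0$ is compact, so the operators $\mathrm{id}+sK$ are semi-Fredholm on the $C^r$ elements of $\prod X_i$. By continuity of the index, $T$ is Fredholm of index zero.

We claim that $|u|_{r_0}\le C|Tu|_{r_0}$ for large $q$ and small $|z|_{r_0+1}$. Otherwise there is a sequence with
$$q\to\infty,\qquad |z|_{r_0+1}\to0,\qquad |u|_{r_0}=1,\qquad |Tu|_{r_0}\to0 .$$
By (20), $|u|_0$ stays away from zero. The component $u_{m+1}$ has mean zero, period $2\pi/q$ and bounded derivative, so it tends uniformly to zero. Along a subsequence, the other components converge in $C^{r_0-1}$ to a nonzero element of the kernel of the original $m\times m$ operator. This contradicts condition 3.

Hence $T$ is invertible on $C^r$ for every $r\ge r_0$, and (20) gives
$$|T^{-1}v|_r\le C_r\big(|v|_r+|z|_{r+1}|v|_{r_0}\big).\tag{21}$$

**Step 2. The Newton correction.** In this step $h$ and $\varphi_i$ denote the perturbed data. Put $\mathcal F(z)=(\mathcal E_i)_i$, where $\mathcal E_i=\mathcal E(h,\varphi_i)$. Averaging the derivative of $S(\varphi,\varphi_+)$ gives
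$$\langle\varphi_i'\,\mathcal E(h,\varphi_i)\rangle_i=\nu_i\,(P_ih)'.\tag{22}$$
Set $u=-T^{-1}(P_ih)_i$ and $n=\sum_jB_ju_j$. Then $n$ is supported in $J$, and $P_i(h+n)=0$ for every $i$. By (22), each function $\varphi_i'\,\mathcal E(h+n,\varphi_i)$ has zero average $\langle\cdot\rangle_i$.

Drop the index $i$. Write $\nabla v=v_+-v$ and $\nabla^-v=v-v_-$, and put $a=\partial_1\partial_2S\cdot\varphi'\varphi_+'$. Note that $a/\nu$ is bounded below. Since $D_\varphi\mathcal E(\varphi')=\mathcal E'$, we have the Levi–Moser identity
$$D_\varphi\mathcal E(\varphi'v)=v\,\mathcal E'+\frac1{\varphi'}\nabla^-(a\nabla v).$$

If $\langle y\rangle=0$, the equation $\nabla v=y$ has the solution $v(t)=\frac1{q_i}\sum_{j=0}^{q_i-1}j\,y(t+j\nu)$, and similarly for $\nabla^-$. So we can solve in turn
$$\nabla^-y=-\varphi'\,\mathcal E(h+n,\varphi),\qquad\nabla v=\frac1a\Big(y-\frac{\langle y/a\rangle}{\langle1/a\rangle}\Big).$$
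Put $V(z)=(n,(\varphi_i'v_i)_i)$. As $\mathcal E$ is linear in $h$,
$$\mathcal F(z)+D\mathcal F(z)V(z)=(v_i\,\mathcal E_i')_i.\tag{23}$$

Four factors of $q$ are lost: one in (22), one in $1/a$, and one in each difference equation. Combine this with (21) and the usual estimates for products and compositions. We find a fixed $d\ge 3$ such that, for small $|z|_{2d}$ and all $r$,
$$|\mathcal F(z)|_r\le C_r(1+|z|_{r+d}),\qquad|V(z)|_r\le C_rq^4\big(|\mathcal F(z)|_{r+d}+|z|_{r+d}|\mathcal F(z)|_d\big).\tag{24}$$
The first two derivatives of $\mathcal F$, as a map from $C^d$ to $C^0$, are bounded uniformly in $q$.

**Step 3. Nash–Moser iteration.** Let $\mathcal S_N$ be a standard smoothing operator at frequency $N$, followed in the first component by multiplication by $\chi$. Since $\chi n=n$, for $r\ge s$ we have
$$|\mathcal S_NV|_r\le C_rN^{r-s}|V|_s,\qquad|V-\mathcal S_NV|_s\le C_rN^{s-r}|V|_r .$$
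Put
$$N_0=q^4,\qquad N_{j+1}=N_j^{3/2},\qquad z_0=0,\qquad z_{j+1}=z_j+\mathcal S_{N_j}V(z_j),$$
and let $b=4d+3$ and $A=4b+10$. We show by induction that $|z_j|_{2d}$ stays small and that $|\mathcal F(z_j)|_0\le N_j^{-A}$. For $j=0$ and large $q$ this follows from Lemma 6.

For $r\ge2d$, (24) gives
$$1+|z_{i+1}|_r\le C_rN_i^{2d+1}(1+|z_i|_r).$$
Since $\prod_{i<j}N_i\le N_j^2$, it follows that $|z_j|_r\le C_rN_j^b$ for all $r$, with new constants independent of $j$ and $q$. The same bound holds for $|\mathcal F(z_j)|_r$.

Interpolate between the inductive bound and a sufficiently high norm, and then use (24). This gives, for all $r$,
$$|\mathcal F(z_j)|_r\le C_rN_j^{1-A},\qquad|V(z_j)|_r\le C_rN_j^{2+b-A}.$$
In particular $|z_{j+1}-z_j|_r\le C_r/N_j$, so $|z_{j+1}|_{2d}$ is still small. By (23) and Taylor's formula,
$$|\mathcal F(z_{j+1})|_0\le C\big(|V|_0|\mathcal F|_1+|V-\mathcal S_{N_j}V|_d+|V|_d^2\big)\le CN_j^{2(2+b-A)}=CN_j^{-1}N_{j+1}^{-A}.$$
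For large $q$ this closes the induction. Thus $z_j$ converges in $C^\infty$ to a solution of $\mathcal F(z)=0$, and
$$|z|_r\le C_rq^{-4}\qquad\text{for all }r .$$

**Step 4. The new system is good.** For large $q$, all the strict inequalities involving the old data persist. The function $p$ of the new frame tends to $h$ in $C^\infty$, so this frame is exact. Condition 3 was proved in Step 1.

In condition 2, the inequality $\sigma_m'>\sigma_{m+1}'$ holds because $\sigma_{m+1}'\to\frac13(\log R)'$. The last inequality, $\sigma_{m+1}'>\frac13(\log R)'$, holds at $z=0$ with a margin of order $q^{-2}$, by (17) and (18). The correction $z$ changes it by only $O(q^{-4})$. ∎

### 6.3. Proof of Theorem B

Apply Proposition 7 repeatedly, with increasing periods chosen from $Q$. Take each period so large that the change at the $m$-th step is at most $\epsilon_m$ in $C^m$, where the $\epsilon_m$ are summable and as small as we wish. Then the support functions converge in $C^\infty$, and so does each frame.

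If the $\epsilon_m$ decrease fast enough, the inequalities $R>0$, $\varphi_i'>0$, $\delta_i<\pi/4$ and $p_i+p_i''>0$ survive in the limit for every $i$. So do the equations $\mathcal E(h,\varphi_i)=0$. The limit table therefore has a $q_i$-porism with a smooth strictly convex caustic for every $i$.

It agrees with the original table outside the given arc. It is not an ellipse, because it is as close as we wish to a table that is not one, and ellipses form a closed set of tables. ∎

## References

[ADK] A. Avila, J. De Simoi, V. Kaloshin, *An integrable deformation of an ellipse of small eccentricity is an ellipse*, Ann. of Math. 184 (2016).

[BM] M. Bialy, A. Mironov, *The Birkhoff–Poritsky conjecture for centrally-symmetric billiard tables*, Ann. of Math. 196 (2022).

[BMMT] A. Bolsinov, V. Matveev, E. Miranda, S. Tabachnikov, *Open problems, questions, and challenges in finite-dimensional integrable systems*, arXiv:1804.03737.

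[BZ] Yu. Baryshnikov, V. Zharnitsky, *Sub-Riemannian geometry and periodic orbits in classical billiards*, Math. Res. Lett. 13 (2006).

[CF] S.-J. Chang, R. Friedberg, *Elliptical billiards and Poncelet's theorem*, J. Math. Phys. 29 (1988).

[G] M. Ghomi, *Shortest periodic billiard trajectories in convex bodies*, Geom. Funct. Anal. 14 (2004).

[H] G. Huang, *Interior caustics and rigidity near noncircular ellipses*, arXiv:2610.24848.

[KK] V. Kaloshin, C. E. Koudjinan, *Non co-preservation of the 1/2 & 1/(2l+1)-rational caustics along deformations of circles*, arXiv:2107.03499.

[Ko] I. Koval, *Local strong Birkhoff conjecture and local spectral rigidity of almost every ellipse*, arXiv:2111.12171.

[KS] V. Kaloshin, A. Sorrentino, *On the local Birkhoff conjecture for convex billiards*, Ann. of Math. 188 (2018).

[KZ] V. Kaloshin, K. Zhang, *Density of convex billiards with rational caustics*, arXiv:1706.07968.

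[L] V. F. Lazutkin, *The existence of caustics for a billiard problem in a convex domain*, Math. USSR Izv. 7 (1973).

[LM] M. Levi, J. Moser, *A Lagrangian proof of the invariant curve theorem for twist mappings*, Proc. Sympos. Pure Math. 69 (2001).

[O] OpenAI, *Continuous phase foliations create analytic caustic collars* and *Rigidity of smooth billiards with a continuous caustic collar*, preprints, September 2026, as cited in [H].

[PR] S. Pinto-de-Carvalho, R. Ramírez-Ros, *Nonpersistence of resonant caustics in perturbed elliptic billiards*, arXiv:1108.5582.

[T] Q. H. Tran, *Tangent lengths and invariants of Poncelet polygons between two circles*, arXiv preprint, November 2026.

[W] M. Weill, *Sur les polygones inscrits et circonscrits à la fois à deux cercles*, J. Math. Pures Appl. (1878).
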